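\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\N}{\mathcal N}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title{The corona theorem outside a compact subset of a Lipschitz graph of slope less than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the corona problem in the complement of a compact set $E\subset\C$. We prove the corona theorem when $E$ is any compact subset of a Lipschitz graph with constant $L<1$, with a bound depending only on $L$, the number of the data and their lower bound. No thickness of $E$ is required. In particular, the theorem holds for all compact subsets of $C^1$ curves. For an arbitrary $E$, we solve the B\'ezout equation at distance greater than $r$ from $E$ with a bound that grows more slowly than any iterated logarithm of $1/r$. Both results follow from a Foldy-Lax type approximation of Cauchy fields by the total charges of clusters.
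\end{abstract}

\section{Introduction and statement of the results}

Let $E\subset\C$ be compact and nonempty, and set $\Omega:=\widehat\C\setminus E$. Let $f=(f_1,\dots,f_n)$ be holomorphic in $\Omega$ and satisfy
\begin{equation}\label{data}
0<\delta\le\max_{1\le j\le n}|f_j|\le\tfrac12\quad\text{in }\Omega.
\end{equation}
The upper bound is only a normalization. The corona problem asks for a bounded holomorphic $g=(g_1,\dots,g_n)$ such that
\begin{equation}\label{bezout}
f\cdot g:=f_1g_1+\dots+f_ng_n=1.
\end{equation}
One says that the corona theorem holds in $\Omega$ if such a $g$ exists for all $n$, $\delta$ and $f$.

\begin{definition}
We use the following notation.
\begin{enumerate}
\item $\Omega_r:=\{z\in\C:\dist(z,E)>r\}$ for $r>0$.
\item A graph of slope $L$ is a set $\Gamma=\{x+i\theta(x):x\in\R\}$ with $|\theta(x)-\theta(x')|\le L|x-x'|$.
\item $\ell_1(s):=\log(e+s)$ and $\ell_{k+1}:=\ell_1\circ\ell_k$.
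\end{enumerate}
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $E$ be a compact subset of a graph of slope $L<1$. For every $f$ satisfying \eqref{data}, the equation \eqref{bezout} has a holomorphic solution in $\Omega$ with $\sup_\Omega|g|\le C(n,\delta,L)$.
\end{theorem}

The same method gives an estimate with no assumption on the geometry.

\begin{theorem}\label{general}
Let $E$ be any compact subset of the closed unit disc, and let $k\ge1$ and $0<r<1$. For every $f$ satisfying \eqref{data}, the equation \eqref{bezout} has a holomorphic solution in $\Omega_r$ with
\[
\sup_{\Omega_r}|g|\le C(n,\delta,k)\,\ell_k(1/r).
\]
\end{theorem}

By a normal families argument, a bound independent of $r$ in Theorem \ref{general} would solve the corona problem for all planar domains. We do not obtain such a bound, and we do not prove the corona theorem for graphs of slope $L\ge1$.

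The corona theorem is due to Carleson \cite{Ca1} for the disc. It extends to finitely connected domains, see for instance \cite{St}, and it fails on some Riemann surfaces by Cole's example \cite{Ga3}. Gamelin \cite{Ga2} showed that the planar problem is local, and Behrens \cite{Be} treated a class of infinitely connected domains. For sets on a line, Carleson \cite{Ca2} proved the theorem when $E$ is homogeneous, that is, of uniformly positive density; see also Jones and Marshall \cite{JM}. Garnett and Jones \cite{GJ} then covered every compact $E\subset\R$, using the symmetry of the domain.

To our knowledge, the results for sets on curves have so far needed either extra smoothness or thickness. Moore \cite{Mo} treated all compact subsets of $C^{1+\alpha}$ curves, see also \cite{EG}. NewDelman \cite{ND} treated homogeneous subsets of Lipschitz graphs of any slope. For certain square Cantor sets, see Handy \cite{Ha}. Theorem \ref{main} needs neither a continuous tangent nor a density condition. We also know of no earlier estimate of the type of Theorem \ref{general}.

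Our use of total charges loosely follows the work of Challa and Sini \cite{CS} on scattering by many small bodies. They show that, up to a controlled error, the field is described by the incident wave and by one total charge per body. They then invert the algebraic system for the charges through a positivity property of the real part of the interaction kernel. Both steps have analogues in the dual of the corona problem. A test function $h$ is the Cauchy field of the charges $\db h$, which we view as a cloud of small bodies near $E$. We group these bodies into clusters at every scale, and we arrange the total charges of the fields $hf_j^k$ in Hankel matrices. The cost of solving \eqref{bezout} is then bounded by the small singular values of these matrices (Proposition \ref{key}). When $L<1$, the interaction $(z-w)^{-2}$ has positive real part on $\Gamma$, and this makes the small singular values summable.

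Several other ingredients are borrowed. Clouds of small discs were used for analytic capacity by Melnikov \cite{Me}. The algebraic correction of a smooth solution is H\"ormander's \cite{Ho}. Paying for changes of direction of a vector martingale by the growth of its norm is an idea of the works \cite{Ja,Uc,ASW}. Our averaging kernel is that of Caffarelli and Silvestre \cite{CaS}. Finally, we use the theorem of Adamjan, Arov and Krein \cite{AAK}.

Localization gives the following consequence of Theorem \ref{main}.

\begin{corollary}\label{cor}
Assume that each point of $E$ has a neighborhood in which $E$ lies, after a rotation, on a graph of slope less than one. Then the corona theorem holds in $\Omega$. In particular, it holds whenever $E$ lies on finitely many disjoint simple $C^1$ curves.
\end{corollary}

Section 2 reduces both theorems to estimates for the singular values of the charge matrices, and proves the corollary. Section 3 proves these estimates. Section 4 is an appendix on the averaging kernel and on the approximation of the field.

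\section{Proof of Theorems \ref{main} and \ref{general}}

We write $a\lesssim b$ for $a\le Cb$. The constant $C$ may depend on $n$, $\delta$, $L$ and on the indices of the singular values involved, but never on $E$, $r$, $f$ or the test functions. We extend $f$ by zero to $E$, so that it maps $\C$ into the polydisc $\mathcal P:=\{\zeta\in\C^n:|\zeta_j|\le\frac12\}$. Distances in $\mathcal P$ are taken in the maximum norm. Integrals in $dz$ or $dw$ are area integrals, and $\mathbb D$ is the unit disc.

\subsection{The averaging kernel}

For $z\in\C$ and $t>0$, set
\[
P_t(z):=\frac{t^{1/2}}{4\pi(t^2+|z|^2)^{5/4}},\qquad W_t(z):=\frac{t^{1/2}}{(t+|z|)^{7/2}}.
\]
Then $\int P_t=1$, $|\nabla_zP_t|\lesssim W_t$ and $\int|\nabla_{z,t}P_t|\,dz\lesssim1/t$. The functions $P_t(z-w)$ and $t^{1/2}$ are annihilated by
\[
\mathcal L:=\Delta_z+\partial_t^2+\frac1{2t}\partial_t .
\]
The diffusion generated by $\mathcal L$ consists of a planar Brownian motion and an independent Bessel process of dimension $3/2$, called the height. The height reaches every lower level almost surely.

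For $0<s<t$, let $K_{t,s}$ be the density of the horizontal displacement accumulated while the height first passes from $t$ to $s$. It is a mixture of centered Gaussians. Optional stopping and the strong Markov property give
\begin{equation}\label{semigroup}
P_t=K_{t,s}*P_s,\qquad K_{t,s'}=K_{t,s}*K_{s,s'}\quad(s'<s<t).
\end{equation}

\subsection{The total charges and the approximation of the field}

Let $F\in C_c^\infty(\C)$ and $x=(z,t)$. We define the total charge of the cluster of size $t$ around $z$ by
\[
Q_F(x):=(P_t*\db F)(z).
\]
Let $\sigma>0$ be a small absolute constant, fixed in the Appendix, and put $t_k:=2^{-k}\sigma t$ for $k\ge0$. For a function $\Phi$ on $\C\times(0,\infty)$, let
\[
\E_k\Phi:=\int K_{t,t_k}(z-w)\,\Phi(w,t_k)\,dw .
\]
Thus $Q_F(x)=\E_kQ_F$. The charges of the subclusters are measured by
\[
\N(F;x):=\sum_{k\ge0}2^{-k}\,\E_k|Q_F|\ \ge\ |Q_F(x)|.
\]
The next lemma is our Foldy-Lax approximation. Up to an incident field, which is affine, the field is controlled by the total charges. The proof is in the Appendix.

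\begin{lemma}\label{FL}
There is a function $A(w)=a_0+a_1w$ such that
\[
\int|F(w)-A(w)|\,W_t(z-w)\,dw\lesssim\N(F;x).
\]
\end{lemma}

We deduce an estimate for nonlinear functions of $f$.

\begin{lemma}\label{flux}
Let $h\in C_c^\infty(\Omega_r)$ satisfy $\N(hf_l^i;x)\le N$ for $1\le l\le n$ and $i=0,1,2$. Let $\Lambda\in C^2(\mathcal P)$ satisfy $\db\Lambda=0$ at all points within distance $d$ of $(P_t*f)(z)$. Then
\[
\Big|\int\Lambda(f(w))\,h(w)\,\db_wP_t(z-w)\,dw\Big|\le C(n,d)\,\|\Lambda\|_{C^2}\,N .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{flux}]
By scaling, let $x=(0,1)$. It suffices to find $c\in\mathcal P$ such that
\begin{equation}\label{center}
|c-(P_1*f)(0)|\le d,\qquad\int|h|\,|f-c|^2\,W_1\le C(n,d)N.
\end{equation}
Indeed, expand $\Lambda$ at $c$. The terms of order zero and one are holomorphic, so they give combinations of $Q_h(x)$ and $Q_{hf_l}(x)$. The remainder is bounded by \eqref{center}.

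Apply Lemma \ref{FL} to each $hf_l^i$. Let $A_0$ be the approximant of $h$, and let $a:=\int|A_0|W_1$. If $a\le C_0N$, then $c=(P_1*f)(0)$ satisfies \eqref{center}. Assume that $a>C_0N$, with $C_0\geq 1$ to be chosen.

By Chebyshev's inequality, there are uniformly separated points $z_1,z_2,z_3\in\mathbb D$ at which all the approximation errors are $O(N)$, and with $|A_0(z_1)|\gtrsim a$. Put $c:=f(z_1)$ and fix $l$. The functions $F_i:=h(f_l-c_l)^i$, $i=0,1,2$, inherit affine approximants $A_i$, with coefficients $O(a)$.

Since $F_0F_2=F_1^2$, the quadratic polynomial $A_0A_2-A_1^2$ is $O(aN)$ at the three points. Hence its derivative at $z_1$ is $O(aN)$. Moreover, $A_1(z_1)$ and $A_2(z_1)$ are $O(N)$. It follows that $A_0(z_1)A_2'=O(aN)$, so both coefficients of $A_2$ are $O(N)$. This proves the second inequality in \eqref{center}, with a constant independent of $C_0$.

On the set $S:=\{|f-c|>d/2\}$ we now have $\int_S|A_0|W_1\le C(n,d)\,a/C_0$. Affine functions of norm one form a compact family, and each of them vanishes at one point at most. Therefore $\int_SP_1\le d/2$ if $C_0$ is large enough. This gives the first inequality in \eqref{center}.
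\end{proof}

\subsection{The charge matrices}

For a trace class operator $M$ on a Hilbert space of sequences, let $s_1(M)\ge s_2(M)\ge\dots$ be its singular values. Let $\|M\|_1$ be its trace norm, and put
\[
\|M\|_{(i)}:=s_1+\dots+s_i,\qquad [M](a):=\langle|M|a,a\rangle .
\]
The Ky Fan norm $\|M\|_{(i)}$ is the maximum of $\Re\tr(\Pi M)$ over the partial isometries $\Pi$ of rank $i$.

All our matrices are complex symmetric. Such a matrix has a Takagi decomposition $M=\sum s_l\xi_l\xi_l^\top$ with orthonormal $\xi_l$. We call $x_l:=\bar\xi_l$ its singular vectors. Then
\begin{equation}\label{takagi}
x_i^\top Mx_l=s_l\delta_{il},\qquad[M](a)=\sum s_l|\xi_l^\top a|^2,\qquad|a^\top Mb|^2\le[M](a)\,[M](b).
\end{equation}

\begin{lemma}\label{positivity}
Let $R$ be an integrable random symmetric trace class matrix with mean $M$, and let $\Delta:=\E\|R\|_1-\|M\|_1$. Then
\[
\big(\E[R](a)\big)^{1/2}\le[M](a)^{1/2}+(2\Delta)^{1/2}|a| .
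\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{positivity}]
Take a contraction $U$ with $UM=|M|$, and write $R=\sum\rho_l\xi_l\xi_l^\top$ in Takagi form. Then
\[
\|R\|_1-\Re\tr(UR)=\sum\rho_l\big(1-\Re\langle U\xi_l,\bar\xi_l\rangle\big)\ge\tfrac12\sum\rho_l|U\xi_l-\bar\xi_l|^2,
\]
and the left-hand side has mean $\Delta$. Also
\[
[R](a)-\langle URa,a\rangle=\sum\rho_l\,(\xi_l^\top a)\,\langle\bar\xi_l-U\xi_l,a\rangle .
\]
By the Cauchy-Schwarz inequality, $X:=\E[R](a)$ satisfies $X\le[M](a)+X^{1/2}(2\Delta)^{1/2}|a|$. The claim follows.
\end{proof}

Let $v(\lambda):=(1,\lambda,\lambda^2,\dots)^\top\in\ell^2$ for $|\lambda|<1$. We identify $\ell^2$ with the Hardy space $H^2$ of $\mathbb D$. A \emph{Hankel field} is a function
\[
H=F\,v(f_j)v(f_j)^\top,\qquad F\in C_c^\infty(\Omega_r),\quad1\le j\le n .
\]
It has rank at most one at each point, and $a^\top Ha=F\,a(f_j)^2$ for $a\in H^2$. Its charge is the measure $\nu:=\db H\,dw$. Since $f$ is holomorphic on the support of $F$, the variation $|\nu|$, taken in trace norm, is comparable to $|\db F|\,dw$. We write $\|\nu\|:=|\nu|(\C)$.

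For a Hankel field, or a finite direct sum of Hankel fields, we define
\[
M(x):=(P_t*\nu)(z),\qquad D(x):=\sum_{k\ge0}2^{-k}\big(\E_k\|M\|_1-\|M(x)\|_1\big),
\]
\[
S_J(H):=\int_0^\infty\!\!\int s_J(M(z,t))\,dz\,\frac{dt}t .
\]
We call $M(x)$ the charge matrix. Lemma \ref{positivity} and \eqref{takagi} give
\begin{equation}\label{filterbound}
\N(a^\top Ha;x)\lesssim[M(x)](a)+D(x)|a|^2 .
\end{equation}

By \eqref{semigroup}, the functions $\int\|M(z,t)\|_1\,dz$ and $\int\|M(z,t)\|_{(i)}\,dz$ are nonincreasing in $t$ and bounded by $\|\nu\|$. The first fact makes $\int D\,dz$ a weighted sum of telescoping differences. The second shows that $\int s_J(M(z,t))\,dz$ has total variation at most $2\|\nu\|$ in $t$. Hence
\begin{equation}\label{sums}
\sum_{l\in\mathbb Z}\ \sup_{2^l\le t\le2^{l+1}}\int D(z,t)\,dz\lesssim\|\nu\|,\qquad
\sum_{l\in\mathbb Z}\ \sup_{2^l\le t\le2^{l+1}}\int s_J(M(z,t))\,dz\lesssim S_J(H)+\|\nu\| .
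\end{equation}

We use the theorems of Adamjan, Arov and Krein and of Kronecker in the following form, see \cite{AAK} and \cite[Chapters 1 and 4]{Pe}.
\begin{quote}
If $M$ is a compact Hankel matrix and $k\ge0$, there is a Blaschke product $B$ of degree at most $k$ such that $|Ma|\le s_{k+1}(M)|a|$ for all $a\in BH^2$.
\end{quote}
Indeed, $M$ is at distance $s_{k+1}(M)$ from a Hankel matrix of rank at most $k$, and the kernel of the latter is such a space $BH^2$.

\begin{lemma}\label{filter}
Let $i\ge1$ and $d>0$. There is $\varepsilon\in(0,\frac12)$ with the following property. To each partial isometry $\Pi$ of rank $i$ on a finite direct sum of copies of $\ell^2$, one can attach a set $Z(\Pi)$ of at most $i$ points. If $M=\bigoplus M_b$ has trace class Hankel blocks and
\[
s_{i+1}(M)<\varepsilon s_i(M),\qquad\|M\|_{(i)}-\Re\tr(\Pi M)\le\varepsilon s_i(M),
\]
then there is a Blaschke product $B$ of degree at most $i$ such that:
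\begin{enumerate}
\item $[M_b](B)\le s_{i+1}(M)$ for every $b$;
\item every zero $\lambda$ of $B$ with $|\lambda|\le\frac34$ lies within distance $d$ of $Z(\Pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{filter}]
Let $k_b$ be the number of singular values of $M_b$ exceeding $s_{i+1}=s_{i+1}(M)$. Then $\sum k_b=i$. Choose $B_b$ of degree at most $k_b$ with $|M_ba|\le s_{i+1}|a|$ on $B_bH^2$, and let $B:=\prod B_b$. Since $B\in B_bH^2$ has norm one, the first assertion holds.

Let $V$ be the span of the first $i$ singular vectors $x_l$ of $M$, and let $\mathcal K:=\bigoplus(H^2\ominus B_bH^2)$. A unit vector orthogonal to $\mathcal K$ has a projection on $V$ of norm at most $s_{i+1}/s_i<\varepsilon$. So each unit vector of $V$ is within $\varepsilon$ of $\mathcal K$. As $\dim\mathcal K\le\dim V$, each unit vector of $\mathcal K$ is also within $\varepsilon$ of $V$.

Next, $\tr(\Pi M)=\sum s_lc_l$ with $c_l=\langle\Pi\bar x_l,x_l\rangle$. We have $|c_l|\le\|\Pi^*x_l\|\le1$ and $\sum|c_l|\le i$. Therefore
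\[
\varepsilon s_i\ge\|M\|_{(i)}-\Re\tr(\Pi M)\ge(s_i-s_{i+1})\sum_{l\le i}(1-|c_l|).
\]
It follows that each unit vector of $V$ is within $2\sqrt\varepsilon$ of the range of $\Pi$.

If $B_b(\lambda)=0$, then the vector $v(\bar\lambda)$, placed in the block $b$, belongs to $\mathcal K$. After normalization, it is within $3\sqrt\varepsilon$ of the range of $\Pi$. Consider all $|\lambda|\le\frac34$ that have this last property for some block, and let $Z(\Pi)$ be a maximal $d$-separated subset of them. Any $i+1$ normalized vectors $v(\bar\lambda)$ with $d$-separated $|\lambda|\le\frac34$ are uniformly linearly independent, in whichever blocks they are placed. For small $\varepsilon$, they cannot all be that close to a space of dimension $i$. Hence $Z(\Pi)$ has at most $i$ points.
\end{proof}

\subsection{An estimate of the smooth solutions by the charge matrices}

Call $(G,\omega)$ \emph{admissible} if $G\in C^1(\Omega_r)^n$, $\omega$ is a locally bounded antisymmetric matrix function, and
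\[
f\cdot G=1,\qquad\max_j|G_j|\le2/\delta,\qquad\db G=\omega f\quad\text{in }\Omega_r .
\]
Admissible pairs form a convex set.

Let $h=(h_{pq})_{p<q}$ with $h_{pq}\in C_c^\infty(\Omega_r)$, and put $\langle\omega,h\rangle:=\sum_{p<q}\int\omega_{pq}h_{pq}$. Let $H_1,\dots,H_m$ be all the Hankel fields
\[
h_{pq}f_l^i\,v(f_j)v(f_j)^\top,\qquad p<q,\quad1\le j,l\le n,\quad i=0,1,2 .
\]

\begin{proposition}\label{key}
For every $J_0\ge1$ and every $h$, there is an admissible pair such that
\[
|\langle\omega,h\rangle|\lesssim\|\db h\|_{L^1}+\sum_{b=1}^mS_{J_0}(H_b).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{key}]
Let $H:=\bigoplus H_b$ and $J:=mJ_0$. Then $S_{J+1}(H)\le\sum_bS_{J_0}(H_b)$ and $\|\nu\|\lesssim\|\db h\|_{L^1}$. Put
\[
I_0:=[\delta/2,\delta],\qquad d_0:=\delta/2,\qquad d_i:=\frac{d_{i-1}}{7(J+n+1)},\qquad d:=d_{J+1}.
\]
Given an interval of length $d_{i-1}$ and at most $J+n$ points, there is a subinterval of length $d_i$ at distance at least $3d_i$ from these points. For $1\le i\le J$, let $\varepsilon_i$ be given by Lemma \ref{filter} for $i$ and $d_i$.

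\medskip\noindent\emph{Step 1: local solutions.} Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For an interval $I\subset I_0$ of length $d$, put $\chi_I(\lambda):=\chi((|\lambda|-\min I)/d)$. For $n$ such intervals $I^1,\dots,I^n$, define
\[
\gamma_j(\zeta):=\frac{\chi_{I^j}(\zeta_j)}{\zeta_j}\prod_{l<j}\big(1-\chi_{I^l}(\zeta_l)\big),\qquad\zeta\in\mathcal P .
\]
Then $|\gamma_j|\le2/\delta$ and $f\cdot\gamma(f)=1$ in $\Omega$. The map $\gamma$ is holomorphic near every $\zeta$ with $|\zeta_j|\notin I^j$ for all $j$.

Write $(a\wedge b)_{pq}:=a_pb_q-a_qb_p$. For two such maps $\gamma,\gamma'$ we have, in $\Omega$,
\begin{equation}\label{wedge}
\gamma(f)-\gamma'(f)=(\gamma\wedge\gamma')(f)\,f,\qquad\db[\gamma(f)]=\big(\db[\gamma(f)]\wedge\gamma(f)\big)f .
\end{equation}

\medskip\noindent\emph{Step 2: a random walk.} Let $T$ be large and $X_0=(z,T)$. Given $X_k=(Z_k,Y_k)$, let $X_{k+1}$ be the exit point of the diffusion from the ball of center $X_k$ and radius $\eta Y_k$. Choose $\eta=\eta(d)<\frac12$ so small that $c_k:=(P_{Y_k}*f)(Z_k)$ satisfies $|c_{k+1}-c_k|\le d$. Stop at the first index $k_*$ with $Y_{k_*}<1/T$.

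The sequence $\log Y_k$ is a random walk with bounded independent increments. Its drift is negative, because $Y_k^{1/2}$ is a nonconstant martingale. So $k_*$ has finite mean, and the mean number of visits of $Y_k$ to any interval $[2^l,2^{l+1}]$ is bounded.

Let $\bE$ denote expectation followed by integration over the starting point $z\in\C$. The displacements of the walk do not depend on $z$. Hence \eqref{sums} gives
\begin{equation}\label{occupation}
\bE\sum_{k\le k_*}\big(D(X_k)+s_{J+1}(M(X_k))\big)\lesssim\|\nu\|+S_{J+1}(H).
\end{equation}

Put $M_k:=M(X_k)$ and $\varphi_k(w):=P_{Y_k}(Z_k-w)$. Up to time $k_*$, the sequences $M_k$, $\varphi_k(w)$ and $\db\varphi_k(w)$ are bounded martingales. Moreover, $\bE\varphi_{k_*}(w)=1$ and $\bE\,\db\varphi_0(w)=0$.

\medskip\noindent\emph{Step 3: the choice of the intervals.} For each $1\le i\le J$ we carry along a partial isometry $\Pi_i$ of rank $i$. At time $0$ it is chosen so that $\tr(\Pi_iM_0)=\|M_0\|_{(i)}$. We say that an \emph{event of level $i$} occurs at time $k\ge1$ if
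\[
\|M_k\|_{(i)}-\Re\tr(\Pi_iM_k)>\varepsilon_is_i(M_k).
\]
In that case we replace $\Pi_i$ by a partial isometry attaining $\|M_k\|_{(i)}$.

The left-hand side above is always nonnegative. Between two consecutive choices of $\Pi_i$, the sequence $\tr(\Pi_iM_k)$ is a martingale. By optional stopping, the mean of the left-hand side at the end of such a period equals the mean increase of $\|M_k\|_{(i)}$ during the period. Summing over the periods, we get
\begin{equation}\label{events}
\bE\sum_{k:\ \text{event of level }i}s_i(M_k)\le\varepsilon_i^{-1}\,\bE\|M_{k_*}\|_{(i)}\le\varepsilon_i^{-1}\|\nu\| .
\end{equation}

At each time we choose nested intervals $I_0\supset I_1\supset\dots\supset I_{J+1}$, with $I_i$ of length $d_i$, as follows.
\begin{itemize}
\item For $1\le i\le J$, the interval $I_i$ is at distance at least $3d_i$ from $\{|\lambda|:\lambda\in Z(\Pi_i)\}$. It is changed only when an event of level at most $i$ occurs.
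\item The interval $I_{J+1}$ is at distance at least $3d$ from the moduli of the $n$ coordinates of $c_k$.
\end{itemize}
All these choices can be made measurably. Let $\gamma^k$ be the map of Step 1 with $I^1=\dots=I^n=I_{J+1}$ at time $k$.

We claim that, for all $k\le k_*$ and $0\le i\le J$, there is a Blaschke product $B$ of degree at most $i$ whose zeros are at distance at least $d$ from the annulus $\{\lambda:|\lambda|\in I_i\}$, and such that
\begin{equation}\label{claim}
\N\big(h_{pq}f_l^{\,i'}B(f_j)^2;X_k\big)\lesssim s_{i+1}(M_k)+D(X_k)\quad\text{for all }p,q,j,l\text{ and }i'=0,1,2 .
\end{equation}
For $i=0$, take $B=1$ and use \eqref{filterbound}. Let $i\ge1$. If $s_{i+1}(M_k)\ge\varepsilon_is_i(M_k)$, the product found for $i-1$ works. Otherwise the current $\Pi_i$ satisfies the hypotheses of Lemma \ref{filter}, and the claim follows from that lemma and \eqref{filterbound}.

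\medskip\noindent\emph{Step 4: the admissible pair.} Define
\[
G(w):=\bE\big[\varphi_{k_*}(w)\,\gamma^{k_*}(f(w))\big].
\]
Then $f\cdot G=1$ and $|G_j|\le2/\delta$.

We pass from $\gamma^{k-1}$ to $\gamma^k$ by changing the intervals $I^1,\dots,I^n$ one at a time. Call the successive maps $\gamma^{k,0}=\gamma^{k-1},\gamma^{k,1},\dots,\gamma^{k,n}=\gamma^k$, and put $\Lambda^{k,j}:=\gamma^{k,j}\wedge\gamma^{k,j-1}$. Let $\gamma^\circ$ be any fixed map from Step 1. The martingale property of $\db\varphi_k$ and \eqref{wedge} give $\db G=\omega f$, where
\begin{equation}\label{omega}
\omega:=\bE\big[\db\varphi_0\,(\gamma^0\wedge\gamma^\circ)(f)\big]
+\bE\sum_{k=1}^{k_*}\sum_{j=1}^n\db\varphi_k\,\Lambda^{k,j}(f)
+\bE\big[\varphi_{k_*}\,\db[\gamma^{k_*}(f)]\wedge\gamma^{k_*}(f)\big].
\end{equation}
The sums converge absolutely, since $k_*$ has finite mean and $\int|\nabla P_t|\lesssim1/t$. Thus $(G,\omega)$ is admissible.

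The first term of \eqref{omega} is $O(1/T)$ uniformly. In the last term, the integrand vanishes at $w$ unless some $|f_j(w)|$ lies in the final interval $I_{J+1}$, which forces $|f(w)-c_{k_*}|\ge3d$. On the support of $h$, this term is therefore bounded by a constant independent of $T$ times
\[
\sup_{t\le1/T}\int P_t(z-w)\,\mathbf 1\{|f(w)-(P_t*f)(z)|\ge3d\}\,dz .
\]
This quantity is at most one, and it tends to zero as $T\to\infty$ because $f$ is continuous at $w$. So both terms contribute $o(1)$ to $\langle\omega,h\rangle$.

It remains to treat the middle term. Let $i$ be the lowest level of an event at time $k$, and put $i:=J+1$ if there is none. The old and the new interval $I_{J+1}$ both lie in $I_{i-1}$, which has not changed. Hence $\Lambda^{k,j}(\zeta)=0$ unless $|\zeta_j|\in I_{i-1}$. Both intervals are at distance at least $2d$ from the moduli of the coordinates of $c_k$. Hence $\Lambda^{k,j}$ is holomorphic within distance $d$ of $c_k$.

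Let $B$ be the product given by \eqref{claim} for the index $i-1$. The function $\Lambda^{k,j}_{pq}(\zeta)/B(\zeta_j)^2$, extended by zero, has a bounded $C^2$ norm and is holomorphic within distance $d$ of $c_k$. Lemma \ref{flux}, applied to this function and to $h_{pq}B(f_j)^2$, gives
\[
\Big|\int\db\varphi_k\,\Lambda^{k,j}_{pq}(f)\,h_{pq}\Big|\lesssim s_i(M_k)+D(X_k).
\]
We sum over $k$ by means of \eqref{occupation} and \eqref{events}, and we take $T$ large.
\end{proof}

\subsection{End of the proof of Theorems \ref{main} and \ref{general}}

Put $\ell:=1$ in the setting of Theorem \ref{main}, and $\ell:=\ell_k(1/r)$ in the setting of Theorem \ref{general}. Propositions \ref{graph} and \ref{iterated} below provide an index $J_0$, depending only on $L$ or on $k$, such that every Hankel field satisfies
\[
S_{J_0}(H)\lesssim\int\Big(\ell+\log^+\frac{\dist(w,E)}r\Big)\,d|\nu|(w).
\]
By Proposition \ref{key}, for each $h$ there is an admissible pair with
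\begin{equation}\label{dual}
|\langle\omega,h\rangle|\le\sum_{p<q}\int\beta\,|\db h_{pq}|,\qquad\beta(w):=C\Big(\ell+\log^+\frac{\dist(w,E)}r\Big).
\end{equation}

Let $\mathcal C$ be the convex set of the distributions $\omega-\db b$ on $\Omega_r$, where $(G,\omega)$ is admissible and $b$ is a measurable antisymmetric matrix with $|b_{pq}|\le\beta$. By \eqref{dual}, for each $h$ some element of $\mathcal C$ has a pairing with $h$ whose real part is nonpositive. By the Hahn-Banach theorem, $0$ lies in the weak closure of $\mathcal C$.

Take a net with $\omega_\alpha-\db b_\alpha\to0$, and put $g_\alpha:=G_\alpha-b_\alpha f$. Then
\[
f\cdot g_\alpha=1,\qquad|g_\alpha|\lesssim\beta,\qquad\db g_\alpha=(\omega_\alpha-\db b_\alpha)f\to0 .
\]
A weak-$*$ cluster point $g$ is a holomorphic solution of \eqref{bezout} in $\Omega_r$ with $|g|\lesssim\beta$. It grows at most logarithmically, so its singularity at $\infty$ is removable. We have $|g|\lesssim\ell$ where $r<\dist(w,E)\le2r$. By the maximum principle, $|g|\lesssim\ell$ in all of $\Omega_r$.

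This proves Theorem \ref{general}. Theorem \ref{main} follows by letting $r\to0$ and using Montel's theorem. \qed

\subsection{Proof of Corollary \ref{cor}}

Fix $\lambda\in E$. After a rotation, there is a closed disc $U$ centered at $\lambda$ such that $E\cap U$ lies on a graph $\Gamma$ of slope less than one. We may assume that $\Gamma$ contains a segment $\Sigma$ disjoint from $U$.

Take a cutoff function supported in the interior of $U$ and equal to one near $\lambda$. Vitushkin's localization operator \cite[Chapter VIII]{Ga1} splits $f$ into a bounded function that is holomorphic off $E\cap U$ and a function that is holomorphic near $\lambda$. Adding a constant to the first part, we obtain a bounded $\tilde f$, holomorphic off $E\cap U$, with $\tilde f-f\to0$ at $\lambda$.

Let $u$ map $\widehat\C\setminus\Sigma$ conformally onto $\mathbb D$, with $u(\lambda)=0$. Then $(\tilde f,u)$ is bounded above and below off $(E\cap U)\cup\Sigma$. Theorem \ref{main} gives bounded $\tilde g,\tilde g_0$ with $\tilde f\cdot\tilde g+u\tilde g_0=1$. Near $\lambda$ we have $|f\cdot\tilde g-1|\le\frac12$, so $\tilde g/(f\cdot\tilde g)$ is a bounded holomorphic solution of \eqref{bezout} in the part of $\Omega$ near $\lambda$.

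Cover $E$ by finitely many such neighborhoods. Use a smooth partition of unity to combine the local solutions with the solution $\bar f/\sum|f_j|^2$ away from $E$. We obtain a bounded $G$ with $f\cdot G=1$, for which $\omega:=\db G\wedge G$ is bounded and is $O(|z|^{-2})$ at infinity. The Cauchy transform $b$ of $\omega\mathbf 1_\Omega$ is bounded, and $g:=G-bf$ is a bounded holomorphic solution. \qed

\section{The small singular values of the charge matrices}

In this section $H$ is a single Hankel field. We first dispose of the small scales. If $w\in\Omega_r$, then $|f(z)-f(w)|\lesssim\min(1,|z-w|/r)$ for all $z\in\C$. Compare $M(z,t)$ with the matrix $Q_F(z,t)\,v(f_j(z))v(f_j(z))^\top$, which has rank at most one. This gives
\[
s_2(M(z,t))\lesssim\int P_t(z-w)\min(1,|z-w|/r)\,d|\nu|(w).
\]
For $t\le r$, the integral of the right-hand side in $z$ is $\lesssim(t/r)^{1/2}\|\nu\|$. Hence
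\begin{equation}\label{small}
\int_0^r\!\!\int s_2(M(z,t))\,dz\,\frac{dt}t\lesssim\|\nu\| .
\end{equation}

\subsection{The case of a graph}

Let $\Gamma$ be a graph of slope $L<1$. Let $\pi(w):=\Re w+i\theta(\Re w)$ and $\mathrm d(w):=|w-\pi(w)|$. If $E\subset\Gamma$, then $\mathrm d(w)\le2\dist(w,E)$.

\begin{proposition}\label{graph}
There is $J_0=J_0(L)$ such that
\[
S_{J_0}(H)\lesssim\int\big(1+\log^+(\mathrm d(w)/r)\big)\,d|\nu|(w).
\]
\end{proposition}

Let $\mu$ be the image of $\nu$ under $w\mapsto\Re w$. Let $p_t(x):=t/(\pi(t^2+x^2))$ be the Poisson kernel of $\R$, and put $u_t:=p_t*\mu$. For $x\in\R$ and $l\ge1$, define
\[
\Delta_l(x,t):=\big(p_{t-2^{-l}t}*\|u_{2^{-l}t}\|_1\big)(x)-\|u_t(x)\|_1\ \ge0,
\]
\[
\mathcal G(x,t):=\sum_{l\ge1}2^{-l/2}\Delta_l(x,t)+\int p_t(x-\Re w)\min(1,\mathrm d(w)/t)^{1/2}\,d|\nu|(w).
\]
The function $\int\|u_t\|_1dx$ is nonincreasing and bounded by $\|\nu\|$. So $\iint\Delta_l\,dx\,dt/t\le l\|\nu\|$, and
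\begin{equation}\label{Gsum}
\int_r^\infty\!\!\int_\R\mathcal G(x,t)\,dx\,\frac{dt}t\lesssim\int\big(1+\log^+(\mathrm d/r)\big)\,d|\nu| .
\end{equation}

We need a way to integrate test functions against $\nu$. By translation and dilation, let $(x,t)=(0,1)$ and $\theta(0)=0$. Put $q(w):=(1+(\Re w)^2)^{-1}$. We say that a Banach space valued function $\phi$ on $\C$ has \emph{size} $\lambda$ if
\[
\|\phi(w)\|\le\lambda q(w),\qquad\|\phi(w)-\phi(w')\|\le\lambda q(w)|w-w'|^{1/2}\quad\text{for }|w-w'|\le1 .
\]
Let $\phi_0(y):=\phi(y+i\theta(y))$ and $\phi_l:=\phi_0-p_{2^{-l}}*\phi_0$. Then $\|\phi_l\|\lesssim2^{-l/2}\lambda q$. Since $u_{2^{1-l}}=p_{2^{-l}}*u_{2^{-l}}$, we have for every $l_0\ge1$
\begin{equation}\label{repr}
\int\phi\,d\nu=\int\phi_0\,u_{2^{-l_0}}\,dy+\sum_{l>l_0}\int\phi_l\,u_{2^{-l}}\,dy+\int(\phi-\phi\circ\pi)\,d\nu .
\end{equation}
The kernels $p_{1-2^{-l}}$ are comparable to $q$. So \eqref{repr} with $l_0=1$, Lemma \ref{positivity} and \eqref{takagi} give, for scalar $\phi$ of size $\lambda$,
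\begin{equation}\label{test}
\Big|\int\phi\,d(a^\top\nu b)\Big|\lesssim\lambda\,\big([u](a)+\mathcal G|a|^2\big)^{1/2}\big([u](b)+\mathcal G|b|^2\big)^{1/2}.
\end{equation}
Here $u:=u_1(0)$ and $\mathcal G:=\mathcal G(0,1)$.

\begin{lemma}\label{rank}
There is $J=J(L)$ such that $s_J(u_t(x))\lesssim\mathcal G(x,t)$ for all $x$ and $t$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{rank}]
We keep the above normalization. In this proof, the constants do not depend on $J$. Assume that $s_J:=s_J(u)>0$ and $\mathcal G\le\varepsilon s_J$, with $\varepsilon\le1$. We show that this is impossible for suitable $\varepsilon$ and $J$.

Let $A$ be the matrix with columns $a_i:=x_i/\sqrt{s_i(u)}$, $i\le J$, where the $x_i$ are the singular vectors of $u$. Put
\[
H':=A^\top HA,\qquad\nu':=A^\top\nu A,\qquad u_t':=A^\top u_tA .
\]
The $J\times J$ matrix $H'$ has rank at most one at each point, and $u'_1(0)$ is the identity. For a unit vector $b\in\C^J$ we have $[u](Ab)=1$ and $|Ab|^2\le1/s_J$. Thus \eqref{test} gives
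\begin{equation}\label{op}
\Big\|\int\phi\,d\nu'\Big\|_{\rm op}\lesssim\lambda\qquad\text{for scalar $\phi$ of size }\lambda .
\end{equation}
The Takagi decomposition shows that $\|u'_t\|_1\le\sum_i[u_t](a_i)$. Hence Lemma \ref{positivity} gives
\begin{equation}\label{nuc}
\int p_{1-2^{-l}}\,\|u'_{2^{-l}}\|_1\,dy\le J\big(1+\sqrt{2\Delta_l/s_J}\big)^2 .
\end{equation}

\emph{An upper bound for the field.} We have $H'=\frac1{\pi z}*\nu'$. For $0<\rho<1$, use a smooth cutoff at scale $\rho$ to write $\frac1{\pi z}=\kappa_\rho(z)+m_\rho(z)$, with $\kappa_\rho$ supported in $|z|\le\rho$ and $m_\rho$ smooth.

For $z,z'\in\mathbb D$, the function $w\mapsto m_\rho(z-w)-m_\rho(z'-w)$ has size $C_\rho$, and \eqref{op} applies to it. The function $w\mapsto\kappa_\rho(\cdot-w)$, with values in $L^1(\mathbb D)$, has size $C\rho^{1/2}$. By \eqref{repr} and \eqref{nuc},
\[
\int_{\mathbb D}\|\kappa_\rho*\nu'\|_1\lesssim\rho^{1/2}J .
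\]
Since $H'(z)-H'(z')$ has rank at most two, its trace is bounded by twice its operator norm. Therefore
\begin{equation}\label{upper}
\int_{\mathbb D}\int_{\mathbb D}|\tr H'(z)-\tr H'(z')|\,dz\,dz'\le C_\rho+C\rho^{1/2}J .
\end{equation}

\emph{A lower bound by positivity.} Let $\psi$ be a smooth radial function with values in $[0,1]$, equal to $0$ on $|w|\le\frac12$ and to $1$ on $|w|\ge1$. Put
\[
\phi(w):=\psi(w)w^{-2}+1-\psi(w).
\]
This function has size $C$. On $\Gamma$ we have
\[
\Re w^{-2}\ge\frac{1-L^2}{1+L^2}\,|w|^{-2},\qquad\text{and hence}\qquad\Re\phi_0\ge cq,\quad c=c(L)>0 .
\]
This is the only place where we use $L<1$.

Let $\tau:=\tr u'_{2^{-l_0}}$. Its mean against $p_{1-2^{-l_0}}$ is $J$. Assume that $\varepsilon':=2^{l_0/2}\varepsilon\le1$. By \eqref{nuc}, the mean of $|\tau|$ lies between $J$ and $J(1+C\sqrt{\varepsilon'})$. Since $\big|\tau-|\tau|\big|^2=2|\tau|(|\tau|-\Re\tau)$, the mean of $\big|\tau-|\tau|\big|$ is $\lesssim J\varepsilon'^{1/4}$. Now \eqref{repr} and \eqref{nuc} give
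\[
\Re\int\phi\,d(\tr\nu')\ge c'J-CJ\big(\varepsilon'^{1/4}+2^{-l_0/2}+\varepsilon\big).
\]
We choose $l_0$ large and then $\varepsilon$ small, so that the right-hand side is at least $c'J/2$.

On the other hand, $\int\phi\,d(\tr\nu')=-\int\db\phi\,\tr H'$. The function $\db\phi$ is bounded, is supported in $\overline{\mathbb D}$ and has integral zero. By \eqref{upper},
\[
c'J/2\le C_\rho+C\rho^{1/2}J .
\]
This is false if we choose $\rho$ small and then $J$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{graph}]
Let $J$ be as in Lemma \ref{rank}, and put $J_0:=2J$. By \eqref{small}, only the scales $t\ge r$ remain.

Let $\nu_\Gamma$ be the image of $\nu$ under $\pi$. We have
\[
\int\|P_t*(\nu-\nu_\Gamma)\|_1\,dz\lesssim\int\min(1,\mathrm d/t)\,d|\nu| .
\]
The integral of this over $t\ge r$, against $dt/t$, is bounded by the right-hand side of \eqref{Gsum}. So we may replace $M$ by $P_t*\nu_\Gamma$.

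Fix $(z,t)$, and put $x:=\Re z$ and $t':=\max(t,\mathrm d(z))$. Then $t+|z-\pi(w)|$ is comparable to $t'+|x-\Re w|$. After the normalization that sends $(x,t')$ to $(0,1)$, the function $w\mapsto P_t(z-\pi(w))$ has size $Ct^{1/2}t'^{-5/2}$.

Let $a,b$ be unit vectors orthogonal to the first $J-1$ singular vectors of $u_{t'}(x)$. By \eqref{test} and Lemma \ref{rank},
\[
|a^\top(P_t*\nu_\Gamma)(z)\,b|\lesssim t^{1/2}t'^{-3/2}\,\mathcal G(x,t').
\]
The same bound therefore holds for $s_{2J}\big((P_t*\nu_\Gamma)(z)\big)$. We integrate in $\Im z$ and in $t\ge r$, against $dt/t$. Each of the regions $\mathrm d(z)\le t$ and $\mathrm d(z)>t$ contributes at most $C\int_r^\infty\mathcal G(x,t')\,dt'/t'$. The result follows from \eqref{Gsum}.
\end{proof}

\subsection{The general case}

\begin{proposition}\label{iterated}
For every $J\ge6$ and every nonzero Hankel field,
\begin{equation}\label{recursion}
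S_J(H)\lesssim\|\nu\|\,\ell_1\big(S_{J-5}(H)/\|\nu\|\big).
\end{equation}
Consequently, if $E\subset\overline{\mathbb D}$ and $r<1$, then for every $k\ge1$
\[
S_{5k-3}(H)\lesssim\ell_k(1/r)\,\|\nu\|+\int\log^+|w|\,d|\nu|(w).
\]
\end{proposition}

The proof rests on the fact that a field of rank one cannot have nearly scalar charges.

\begin{lemma}\label{scalar}
Let $H'$ be a smooth, compactly supported field of symmetric $6\times6$ matrices of rank at most one. Let $H^\circ:=H'-\frac16(\tr H')\,\mathrm{Id}$. Then
\[
|Q_{\tr H'}(x)|\lesssim N:=\sum_{i,l}\N(H^\circ_{il};x).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{scalar}]
Let $x=(0,1)$, and approximate the entries of $H^\circ$ by Lemma \ref{FL}. Choose uniformly separated points $z_1,z_2\in\mathbb D$ at which the errors are $O(N)$. Write $H'(z_i)=\psi_i\psi_i^\top$. Choose orthonormal $e,e'\in\R^6$ orthogonal to the real and imaginary parts of $\psi_1$ and $\psi_2$, and put $a:=(e+ie')/\sqrt2$.

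Since $a^\top a=0$, we have $a^\top H'a=a^\top H^\circ a$. This function vanishes at $z_1$ and $z_2$, so its affine approximant has coefficients $O(N)$. Hence $\int|a^\top H'a|W_1\lesssim N$. The same holds for $\bar a$.

Because $H'$ has rank at most one, $|a^\top H'\bar a|^2=|a^\top H'a|\,|\bar a^\top H'\bar a|$. Therefore $\int|a^\top H'\bar a|W_1\lesssim N$, and the total charge of $a^\top H'\bar a$ is $O(N)$. Finally, $\frac16\tr H'=a^\top H'\bar a-a^\top H^\circ\bar a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{iterated}]
Fix $x=(z,t)$, and write $s_i:=s_i(M(x))$, with singular vectors $x_i$. Let $k_0$ be a large integer. Let $R$ be the random matrix $M(w,t_{k_0})$ under the average $\E:=\E_{k_0}$, so that $\E R=M(x)$. Put
\[
\mathcal G(x):=D(x)+\sum_{i\le J}\big(\E\|R\|_{(i)}-\|M(x)\|_{(i)}\big).
\]
As in \eqref{sums}, we have $\iint\mathcal G\,dz\,dt/t\le C(k_0)\|\nu\|$.

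For $J-5\le i\le J$, let $\pi_i:=s_i+\dots+s_J$, and let $\pi_i(R)$ be the same sum for $R$. Since $\pi_i=\|M(x)\|_{(J)}-\|M(x)\|_{(i-1)}$, convexity gives
\begin{equation}\label{drift}
\E\pi_i(R)\le\pi_i+\mathcal G .
\end{equation}
When $s_J>0$, put $\vartheta_i:=\pi_i(R)/\pi_i$.

\medskip\noindent\emph{Step 1.} We claim that, for suitable $k_0$ and $\varepsilon>0$,
\begin{equation}\label{spread}
s_J>0\ \text{ and }\ \mathcal G\le\varepsilon s_J\quad\Longrightarrow\quad\sum_{i=J-5}^{J-1}\E\big(\sqrt{\vartheta_i}-\sqrt{\vartheta_J}\big)^2\ge\varepsilon .
\end{equation}
Assume that the sum is smaller than $\varepsilon$. The constants in this step do not depend on $k_0$. By \eqref{drift} and the Cauchy-Schwarz inequality, $\E|\vartheta_i-\vartheta_J|\lesssim\sqrt\varepsilon$. As $\pi_i\le6s_i$, we get
\begin{equation}\label{proportional}
\E|s_i(R)-\vartheta_Js_i|\lesssim\sqrt\varepsilon\,s_i,\qquad J-5\le i\le J .
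\end{equation}

Let $R_{il}:=x_i^\top Rx_l$ and $e_i:=\|R\|_{(i)}-\sum_{l\le i}\Re R_{ll}$, with $e_0:=0$. Then $e_i\ge0$ and $\E e_i\le\varepsilon s_J$. Also $s_i(R)-\Re R_{ii}=e_i-e_{i-1}$.

For any unit vector $y$ orthogonal to $x_1,\dots,x_{i-1}$, the variational formula for the Ky Fan norm gives $|y^\top Rx_i|\le\Re R_{ii}+e_i$. Consequently,
\[
|\Im R_{ii}|^2+\sum_{i<l\le J}|R_{li}|^2\le e_i\,(2\Re R_{ii}+e_i).
\]
The last factor is nonnegative and has mean at most $3s_i$. So $\Im R_{ii}$ and $R_{li}$, for $l>i$, have mean absolute value $\lesssim\sqrt{\varepsilon s_Js_i}$.

Let $A$ have the six columns $x_i/\sqrt{s_i}$, $J-5\le i\le J$, and put $H':=A^\top HA$. Together with \eqref{proportional}, the last estimates show that
\[
\E\|A^\top RA-\vartheta_J\,\mathrm{Id}\|_1\lesssim\sqrt\varepsilon .
\]
Thus the entries of $H^\circ$ satisfy $\E_k|Q_{H^\circ_{il}}|\lesssim\sqrt\varepsilon$ for $k=k_0$. By \eqref{semigroup}, the same holds for all $k\le k_0$. By Lemma \ref{positivity}, the terms with $k>k_0$ contribute $\lesssim2^{-k_0}+\varepsilon$ to $\N(H^\circ_{il};x)$. Lemma \ref{scalar} now gives
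\[
6=Q_{\tr H'}(x)\lesssim\sqrt\varepsilon+2^{-k_0}.
\]
This is false for large $k_0$ and small $\varepsilon$, which proves \eqref{spread}. We fix these two numbers.

\medskip\noindent\emph{Step 2.} On $\{0\le y\le\xi\}$, let $\Psi(\xi,y):=y\log(e\xi/y)$, with $\Psi(\xi,0):=0$. This function is concave, is increasing in each variable, and satisfies $0\le\Psi\le\xi$. Put
\[
\Phi(M):=\sum_{i=J-5}^{J-1}\Psi\big(\pi_i(M),s_J(M)\big).
\]
We claim that
\begin{equation}\label{lyapunov}
c\,s_J\le\Phi(M(x))-\E\Phi(R)+C\,\mathcal G\,\ell_1(s_{J-5}/\mathcal G),
\end{equation}
where the last term is read as zero if $\mathcal G=0$.

Assume first that $s_J>0$ and $\mathcal G\le\varepsilon s_J$. A direct computation gives
\[
\Psi(b\xi,ay)=by+ay\log(\xi/y)-y\big(a\log(a/b)-a+b\big),
\]
and the last bracket is at least $(\sqrt a-\sqrt b)^2$. Take $(\xi,y)=(\pi_i,s_J)$ and $(b,a)=(\vartheta_i,\vartheta_J)$. By \eqref{drift},
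\[
\Psi(\pi_i,s_J)-\E\Psi\big(\pi_i(R),s_J(R)\big)\ge s_J\,\E\big(\sqrt{\vartheta_i}-\sqrt{\vartheta_J}\big)^2-\mathcal G\big(1+\log(\pi_i/s_J)\big).
\]
Since $s_J\ge\mathcal G$, summing over $i$ and using \eqref{spread} gives \eqref{lyapunov}.

In the remaining case, $s_J\le\mathcal G/\varepsilon$. Jensen's inequality and \eqref{drift} give
\[
\E\Phi(R)\le\sum_i\Psi(\pi_i+\mathcal G,s_J+\mathcal G)\lesssim\mathcal G\,\ell_1(s_{J-5}/\mathcal G),
\]
and \eqref{lyapunov} follows again.

\medskip\noindent\emph{Step 3.} Integrate \eqref{lyapunov} against $dz\,dt/t$. The terms with $\Phi$ telescope in $t$, and $0\le\int\Phi(M(z,t))\,dz\lesssim\|\nu\|$. The function $(\mathcal G,s)\mapsto\mathcal G\,\ell_1(s/\mathcal G)$ is concave, homogeneous of degree one and increasing in $\mathcal G$. So Jensen's inequality gives \eqref{recursion}.

Finally, $\nu(\C)=0$, and therefore $\int\|M(z,t)\|_1dz\lesssim\int\min(1,|w|/t)\,d|\nu|$. We use this bound for $t\ge1$, the bound $\|\nu\|$ for $r\le t\le1$, and \eqref{small} for $t\le r$. This gives
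\[
S_2(H)\lesssim\ell_1(1/r)\,\|\nu\|+\int\log^+|w|\,d|\nu| .
\]
We apply \eqref{recursion} $k-1$ times, using $\ell_1(a+b)\le\ell_1(a)+b$ and $\ell_1(Ca)\lesssim\ell_1(a)$.
\end{proof}

For $E\subset\overline{\mathbb D}$ and $r<1$, we have $\log^+|w|\lesssim1+\log^+(\dist(w,E)/r)$. So Proposition \ref{iterated} gives the estimate used in Section 2.5.

\section{Appendix}

We prove a lower bound for the kernel $K_{t,s}$, and then Lemma \ref{FL}.

\begin{lemma}\label{kernel}
If $\sigma$ is small enough, then $K_{t,s}\gtrsim P_t$ for all $s\le\sigma t$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{kernel}]
We identify densities with measures. We have $P_t(|z|>\rho)=(1+\rho^2/t^2)^{-1/4}$. Let $\rho\ge t$. By \eqref{semigroup},
\[
K_{t,s}(|z|>\rho)\ge P_t(|z|>2\rho)-P_s(|z|>\rho)\ge(5^{-1/4}-\sigma^{1/2})(t/\rho)^{1/2}.
\]
By the symmetry of $P_s$, for $a>1$,
\[
K_{t,s}(|z|>a\rho)\le2P_t(|z|>a\rho)\le2a^{-1/2}(t/\rho)^{1/2}.
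\]
So, for a large absolute constant $a$, the annulus $\rho<|z|\le a\rho$ has mass $\gtrsim(t/\rho)^{1/2}$. The density $K_{t,s}$ is radial and nonincreasing. Hence it is $\gtrsim t^{1/2}\rho^{-5/2}$ on $|z|\le\rho$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{FL}]
By scaling, let $x=(0,1)$. Put $\mu:=\db F$, and let $\|\cdot\|$ be the norm of $L^1(P_1\,dz)$. We have $P_1*P_s\lesssim P_1$ for $s\le1$. So convolution with a function bounded by $P_s$ is a bounded operator for this norm, uniformly in $s\le1$.

Let $\rho$ be a Schwartz function whose Fourier transform equals $1$ on $|\xi|\le1$ and vanishes on $|\xi|\ge2$. Put $\rho_k:=4^k\rho(2^k\cdot)$. Since $P_\sigma(w)\lesssim\sigma^{1/2}|w|^{-5/2}$, we have $|\rho_1-\rho_1*P_\sigma|\lesssim\sigma^{1/2}P_1$. By scaling,
\[
|\rho_{k+1}-\rho_{k+1}*P_{t_k}|\lesssim\sigma^{1/2}P_{2^{-k}} .
\]
From $\rho_k=\rho_{k+1}*\rho_k$ we get
\[
\rho_k*\mu=\rho_k*(P_{t_k}*\mu)+(\rho_{k+1}-\rho_{k+1}*P_{t_k})*(\rho_k*\mu).
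\]
Hence $\|\rho_k*\mu\|\le C\|P_{t_k}*\mu\|+C\sigma^{1/2}\|\rho_k*\mu\|$. We now fix $\sigma$ so small that $C\sigma^{1/2}\le\frac12$ and that Lemma \ref{kernel} holds. Then
\begin{equation}\label{mollified}
\sum_{k\ge0}2^{-k}\|\rho_k*\mu\|\lesssim\N(F;x).
\end{equation}

The Fourier transform of $\rho_1-\rho_0$ vanishes near the origin. So $\rho_1-\rho_0=\db\psi$ for a Schwartz function $\psi$, and
\[
(\rho_{k+1}-\rho_k)*F=2^{-k}\,\big(4^k\psi(2^k\cdot)\big)*(\rho_{k+2}*\mu).
\]
Summing over $k$ and using \eqref{mollified}, we obtain $\|F-\rho_0*F\|\lesssim\N(F;x)$. Since $W_1\lesssim P_1$, it remains to approximate
\[
(\rho_0*F)(z)=\frac1\pi\int\frac{(\rho_0*\mu)(w)}{z-w}\,dw .
\]
For $|w|\le1$ we have $\int W_1(z)|z-w|^{-1}dz\lesssim1$. For $|w|>1$ we write
\[
\frac1{z-w}=-\frac1w-\frac z{w^2}+\frac{z^2}{w^2(z-w)} .
\]
The first two terms produce the affine function $A$. The last one satisfies
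\[
\int\frac{|z|^2\,W_1(z)}{|w|^2|z-w|}\,dz\le|w|^{-2}\int\frac{dz}{|z|^{3/2}|z-w|}\lesssim|w|^{-5/2}\lesssim P_1(w).
\]
Therefore $\int|\rho_0*F-A|\,W_1\lesssim\|\rho_0*\mu\|$, and \eqref{mollified} completes the proof.
\end{proof}

\end{document}
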